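\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Min}{M_{\rm in}}
\newcommand{\Mout}{M_{\rm out}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\title[Homoclinics near critical levels of contact type]{Homoclinics to Lyapunov orbits near critical energy levels of contact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a smooth Hamiltonian on a symplectic $4$-manifold, with a saddle-center $p_c$ lying in a compact singular subset $S_0$ of $H^{-1}(0)$. For small $E>0$ the level $H^{-1}(E)$ contains a region $S_E$ near $S_0$, bounded by a $2$-sphere whose equator is the Lyapunov orbit. Assuming only that $S_0$ is of contact type away from $p_c$, we prove that for every small $E>0$ the region $S_E$ contains infinitely many homoclinics to the Lyapunov orbit and infinitely many periodic orbits. The entropy is positive unless the stable and unstable branches coincide. No assumption is made on convexity, indices, analyticity, genericity or the topology of $S_0$. The same conclusions hold in the planar circular restricted three-body problem, slightly above the first Lagrange value, for every mass ratio. The proof does not use pseudo-holomorphic curves.
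\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A saddle-center equilibrium of a Hamiltonian system with two degrees of freedom opens a neck in the energy levels just above it. The neck contains a hyperbolic periodic orbit, the Lyapunov orbit, whose stable and unstable cylinders enclose the trajectories that pass through. This local picture goes back to Conley \cite{Con}. Whether the two cylinders meet is a global question. For the restricted three-body problem with small mass ratio it was studied by McGehee \cite{McG} and by Llibre, Mart\'inez and Sim\'o \cite{LMS}.

The main tool for this question has been a foliation by surfaces transverse to the flow. It carries a cross-section of the unstable cylinder from leaf to leaf, and preservation of area forces an intersection with the stable cylinder. This argument is due to Hofer, Wysocki and Zehnder \cite{HWZ}; see also \cite{BGS}. De Paulo and Salom\~ao \cite[Theorem 1.9]{dPS1} constructed such a foliation, called a $2-3$ foliation, just above a strictly convex critical level in $\R^4$, assuming Moser's normal form at the saddle-center. They deduced that a homoclinic exists. For real-analytic Hamiltonians they later obtained infinitely many homoclinics and periodic orbits, and positive entropy unless the cylinders coincide \cite{dPS2}.

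Convexity has since been replaced by conditions on Conley--Zehnder indices and linking numbers \cite{dPHKS,LS1}, and convex mechanical systems with several saddles were treated in \cite{dPKSS}. Liu and Salom\~ao verified such conditions in the restricted three-body problem for mass ratios near $\frac12$ \cite{LS1} and near $0$ \cite{LS3}, and in Hill's lunar problem \cite{LS2}. The existence of homoclinics for an arbitrary mass ratio is recorded as an open problem in the introduction of \cite{dPHKS}. In other directions, Bernard \cite{Ber} found homoclinics for some energies by variational methods, and transverse surfaces are available for nondegenerate or generic Reeb flows \cite{CDR,CM}.

In this paper we show that the contact condition alone gives the dynamical conclusions of \cite{dPS1,dPS2}, for every small positive energy. In place of a foliation we use a property of the time that a trajectory needs to leave the region behind the neck: if no other periodic orbit is as short as the Lyapunov orbit, this time cannot tend to infinity continuously along a transverse path of finite length. This is a relative of the theorem of Eliashberg and Hofer \cite{EH} that in dimension three a trapped Reeb orbit forces a periodic one; see \cite{GZ} for a version with an action bound and \cite{GRZ} for its failure in higher dimensions. Their proof uses holomorphic disks. Ours uses Stokes' theorem and the Jordan curve theorem.

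We give the hypotheses in \S\ref{s_saddle}--\S\ref{s_chambers}, the results in \S\ref{s_main} and applications in \S\ref{s_app}. Section \ref{s_proof} reduces the results to four propositions, which are proved in Sections \ref{s_contact}--\ref{s_dyn}.

\subsection{Saddle-center equilibrium points}\label{s_saddle}

Let $(W,\omega)$ be a symplectic $4$-manifold and $H:W\to\R$ a smooth function, with $i_{X_H}\omega=-dH$. An equilibrium $p_c$ is a \emph{saddle-center} if its eigenvalues are $\pm\alpha$ and $\pm i\nu$ with $\alpha,\nu>0$. After adding a constant to $H$ and possibly changing its sign, there are coordinates $z=(q_1,q_2,p_1,p_2)$ centered at $p_c$ with $\omega=\sum dp_i\wedge dq_i$ and
\begin{equation}\label{quad}
H=-\alpha q_1p_1+\frac{\nu}{2}(q_2^2+p_2^2)+O(|z|^3).
\end{equation}
By the center manifold theorem \cite{Kel}, a $C^3$ change of coordinates tangent to the identity takes the center-stable and center-unstable manifolds to $\{p_1=0\}$ and $\{q_1=0\}$. We keep the same letters for the new coordinates. Then \eqref{quad} still holds, and
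\begin{equation}\label{straight}
\dot q_1=-a\,q_1,\qquad \dot p_1=b\,p_1,
\end{equation}
where $a,b$ are continuous functions equal to $\alpha$ at $p_c$. Near $p_c$ the level $H^{-1}(0)$ is a double cone, whose halves are distinguished by the sign of $q_1+p_1$.

\subsection{Singular subsets of contact type}\label{s_hyp}

We make two assumptions.

\medskip\noindent
{\bf Hypothesis 1 (compactness).} {\it There is a connected component $\dot S_0$ of $H^{-1}(0)\setminus\{p_c\}$, without critical points of $H$, such that $S_0=\dot S_0\cup\{p_c\}$ is compact and contains exactly one half of the cone, say the half with $q_1+p_1\geq0$.}

\medskip\noindent
{\bf Hypothesis 2 (contact type).} {\it There is a smooth $1$-form $\lambda$ on a neighborhood of $S_0$ such that $d\lambda=\omega$ and $\lambda(X_H)>0$ on $\dot S_0$.}

\medskip
For small $E>0$, let $S_E$ be the compact part of $H^{-1}(E)$ close to $S_0$ that is given by $q_1+p_1\geq0$ near $p_c$. Its boundary is the $2$-sphere $\{q_1+p_1=0\}\cap H^{-1}(E)$, which contains the \emph{Lyapunov orbit}
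$$P_E=\{q_1=p_1=0\}\cap H^{-1}(E).$$

\subsection{Chambers}\label{s_chambers}

Most of our work takes place on a single energy level. The following setting is close to that of \cite{LS1}. Let $\lambda$ be a smooth contact form on a $3$-manifold, with Reeb vector field $R$ and flow $\varphi_t$.

\begin{definition}\label{def_chamber}
A \emph{chamber} is a compact domain $M$ whose boundary is a $C^3$ two-sphere $U_1\cup P\cup U_2$ with the following properties.
\begin{itemize}
\item $P$ is a hyperbolic periodic orbit. The field $R$ points strictly into $M$ along the open hemisphere $U_1$, and strictly out of $M$ along $U_2$.
\item Near $P$ there are $C^3$ coordinates $(\vartheta,q,p)\in\R/\Z\times\R^2$ in which $P=\{q=p=0\}$, $M=\{q+p\geq0\}$ and
$$\dot\vartheta>0,\qquad \dot q=-aq,\qquad \dot p=bp,$$
with $a,b$ positive and continuous.
\end{itemize}
We write $W^s$ and $W^u$ for the branches in $M$ of the stable and unstable manifolds of $P$. They extend $\{p=0,\,q>0\}$ and $\{q=0,\,p>0\}$.
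\end{definition}

\subsection{Main statement}\label{s_main}

Our main result is the following.

\begin{theo}\label{main1}
Let $H$ be a smooth Hamiltonian on a symplectic $4$-manifold, with a saddle-center satisfying Hypotheses 1 and 2. Then for every sufficiently small $E>0$:
\begin{itemize}
\item[(i)] the interior of $S_E$ contains infinitely many homoclinic orbits to $P_E$;
\item[(ii)] the interior of $S_E$ contains infinitely many periodic orbits;
\item[(iii)] either the branches in $S_E$ of the stable and unstable manifolds of $P_E$ coincide, or $S_E$ contains a compact invariant set with positive topological entropy.
\end{itemize}
\end{theo}

It follows from a statement in which nothing is assumed to be small.

\begin{theo}\label{main2}
Let $M$ be a chamber and let $T$ be the least period of $P$. Assume that every other periodic orbit in $M$ has least period greater than $T$. Then {\rm (i)--(iii)} hold for $M$ and $P$.
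\end{theo}

\begin{remark}
Theorem \ref{main1} contains the homoclinic assertion of \cite[Theorem 1.9]{dPS1} and the main theorem of \cite{dPS2}; see \S\ref{s_app}. It does not produce a $2-3$ foliation, and $S_E$ need not be a ball. We also do not treat regions with several necks, as \cite{dPHKS,dPKSS,LS1,LS3} do.
\end{remark}

\begin{remark}\label{sharp}
The hypothesis of Theorem \ref{main2} is sharp: ``greater than $T$'' cannot be replaced by ``at least $T$''. Let
$$H=\tfrac12(y_1^2+y_2^2+x_2^2)+V(x_1),$$
where $V=-x_1^2/2$ near $0$, $V<0$ on $(0,1)\cup(1,2)$, $V(1)=V(2)=0$, $V''(1)<0$ and $V'\geq1$ on $[2,\infty)$. For $E>0$ the set $\{H=E,\ x_1\geq0\}$ is a chamber, for the form \eqref{mech} below. A periodic orbit in it has $e=\frac12y_1^2+V(x_1)\leq0$ and action at least $2\pi(E-e)$. There are two periodic orbits with $e=0$, namely $P=\{x_1=y_1=0\}$ and $Q=\{x_1=1,\ y_1=0\}$, and both have action $2\pi E$. Every orbit in $W^u$ converges to $Q$, so $P$ has no homoclinic in the chamber. The example also shows that a second critical point cannot be allowed in Hypothesis 1.
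\end{remark}

\subsection{Applications}\label{s_app}

Suppose that $W=\R^4$ and that the radial field $Y=\frac12(w-w_0)$ satisfies $dH(Y)>0$ on $\dot S_0$. Then Hypothesis 2 holds with $\lambda=i_Y\omega$. This covers all star-shaped singular subsets, and in particular the strictly convex ones, see \cite[\S1.2]{dPS1}.

For mechanical systems Hypothesis 2 is automatic.

\begin{corollary}
Let $H=\frac12|y|^2+V(x)$ on the cotangent bundle of a Riemannian surface. Let $\Omega$ be a component of $\{V<0\}$ with compact closure. Assume that the only critical point of $V$ on $\partial\Omega$ is a nondegenerate saddle, and that $\Omega$ contains just one of the two sectors of $\{V<0\}$ at this saddle. Then {\rm (i)--(iii)} hold over $\Omega$ for all small $E>0$.
\end{corollary}

Indeed, for small $\eta>0$ the standard primitive
\begin{equation}\label{mech}
\lambda=y\,dx-\eta\,d\langle y,\nabla V\rangle\quad\text{satisfies}\quad \lambda(X_H)=|y|^2-\eta\nabla^2V(y,y)+\eta|\nabla V|^2,
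\end{equation}
which is positive over $\overline\Omega$ except at equilibria.

The planar circular restricted three-body problem with mass ratio $0<\mu<1$ has the Hamiltonian
$$H_\mu=\frac12|p+iq|^2-\frac{\mu}{|q-(1-\mu)|}-\frac{1-\mu}{|q+\mu|}-\frac12|q|^2,\qquad q,p\in\mathbb{C}.$$
Its first Lagrange point $l_1$ is a saddle-center, with energy $L_1(\mu)$. Slightly above this energy, the bounded component of the energy level becomes $\R P^3\#\R P^3$ once collisions are regularized. A sphere through the Lyapunov orbit cuts it into two regions, one around each primary.

\begin{corollary}\label{rtbp}
For every $0<\mu<1$ there is $\epsilon>0$ such that, for all $L_1(\mu)<E<L_1(\mu)+\epsilon$, statements {\rm (i)--(iii)} hold for the regularized flow in each of the two regions.
\end{corollary}

This answers the question in \cite{dPHKS} mentioned above. The orbits obtained may pass through regularized collisions.

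\subsection{An open question}

Does Theorem \ref{main1} hold without Hypothesis 2? We could neither prove nor disprove this. The contact condition enters through formula \eqref{lag} below, which expresses differences of transit times by areas. We know of no substitute for it on a general energy level.

\section{Proof of the main statement}\label{s_proof}

The proof has four steps, Propositions \ref{step1}, \ref{step2}, \ref{step3} and \ref{step4}. The first reduces Theorem \ref{main1} to Theorem \ref{main2}. The second is the heart of the paper. The third produces a crossing of $W^u$ and $W^s$ unless they coincide, and the fourth draws the dynamical consequences.

\begin{prop}\label{step1}
Assume Hypotheses 1 and 2. For all small $E>0$, the set $S_E$ is a chamber for a contact form whose Reeb field is a positive multiple of $X_H$. The Reeb period of $P_E$ is $O(E)$, and the Reeb periods of all other periodic orbits in $S_E$ are bounded below by a positive constant independent of $E$.
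\end{prop}

Except in Section \ref{s_contact}, $M$ now denotes a chamber satisfying the hypothesis of Theorem \ref{main2}. We first replace $U_1$ and $U_2$ by closed transverse disks.

Fix a small neighborhood $\N=\{|q|,|p|\leq\delta\}$ of $P$. The only full orbit in $\N$ is $P$. Put
$$C^u=\{q=0,\ p=\delta\},\qquad C^s=\{q=\delta,\ p=0\}.$$
An orbit starting on $U_1$ close to $P$ stays in $\N\cap\{q<0\}$ until it reaches $\{p=\delta\}$. These orbits fill a one-sided neighborhood of $C^u$ in $\{p=\delta\}$. Let $\sigma:U_1\to(0,\infty)$ be a $C^3$ function that equals this travel time close to $P$, does not exceed it in a collar of $P$, and is a very small constant outside the collar. Define
$$B^u=\{\varphi_{\sigma(x)}(x):x\in U_1\}\cup C^u,\qquad \Min=\{\varphi_t(x):x\in U_1,\ 0\leq t<\sigma(x)\}.$$
Then $B^u\subset\Int M$ is an embedded closed disk, transverse to $R$, with boundary $C^u$, and $B^u\cap\N\subset\{q\leq0\}$. Reversing time gives a disk $B^s$ with boundary $C^s$ and $B^s\cap\N\subset\{p\leq0\}$, and a set $\Mout$.

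The sets $\Min$ and $\Mout$ are disjoint and open in $M$. The compact set
$$K=M\setminus(\Min\cup\Mout)$$
meets $\partial M$ only in $P$, and equals $\{q,p\geq0\}$ near $P$. An orbit segment in $M$ meets each of $B^u$ and $B^s$ at most once, and it cannot go from $K$ to $\Min$ or from $\Mout$ to $K$. We also use the larger transverse disks
$$\Sigma^u=B^u\cup\{p=\delta,\ 0\leq q\leq\delta/2\},\qquad \Sigma^s=B^s\cup\{q=\delta,\ 0\leq p\leq\delta/2\}.$$

The form $d\lambda$ is an area form on transverse surfaces, is preserved by holonomy, and vanishes on invariant surfaces. By Stokes' theorem, $B^u$ and $B^s$ have area $T$. Likewise, a rectifiable Jordan curve $c$ in $\Sigma^u$ or $\Sigma^s$ encloses the area $|\int_c\lambda|$.

Let $\T$ be the set of points $z\in M$ whose forward orbit reaches $B^s$ without leaving $M$. Let $\tau(z)\geq0$ be the time this takes, and put $\pi(z)=\varphi_{\tau(z)}(z)\in B^s$. Near $z\in\T$ there is a unique $C^3$ function $\tilde\tau$ with $\tilde\tau(z)=\tau(z)$ and $\varphi_{\tilde\tau(w)}(w)\in\Sigma^s$ for all $w$. If $\tau(z)>0$, $z\in\Int M$ and $\pi(z)\in\Int B^s$, then $\tau=\tilde\tau$ near $z$. In general $\tau$ is discontinuous at points over $C^s$, which is the reason for the next definition.

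\begin{definition}
An \emph{admissible path} is a Lipschitz path, defined on a bounded interval, that lies in $\T$ and in a compact transverse surface, and along which $\tau$ is continuous.
\end{definition}

\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] If $\gamma:[0,1]\to\T$ is admissible, then $\pi\circ\gamma$ is Lipschitz and
\begin{equation}\label{lag}
\tau(\gamma(1))-\tau(\gamma(0))=\int_{\pi\circ\gamma}\lambda-\int_\gamma\lambda.
\end{equation}
If $\gamma(0)\neq\gamma(1)$, the image of $\gamma$ contains a simple admissible arc with the same endpoints and no greater length.
\item[(b)] If $\gamma:[0,1)\to\T$ is admissible, then either $\tau(\gamma(s))\to\infty$ as $s\to1$, or $\gamma$ extends to an admissible path on $[0,1]$.
\end{itemize}
\end{lem}

\begin{proof}
Distinct times at which an orbit meets $\Sigma^s$ differ by at least a fixed positive amount. Hence, if $\tau=\tilde\tau$ at one point of an admissible path, they agree along the path for as long as $\tilde\tau$ is defined. The map $w\mapsto\varphi_{\tilde\tau(w)}(w)$ pulls $\lambda$ back to $\lambda+d\tilde\tau$, which gives \eqref{lag}. The image of a rectifiable path contains a simple arc with the same endpoints and no greater length, and $\tau$ is continuous on the compact image of $\gamma$. This proves (a).

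For (b), let $y$ be the limit point of $\gamma$, and suppose that $\tau(\gamma(s_n))\to t<\infty$ for some $s_n\to1$. Then $y\in\T$ and $\tau(y)=t$. The function $\tilde\tau$ defined near $y$ agrees with $\tau$ at $\gamma(s_n)$ for large $n$, and hence on a final part of $\gamma$.
\end{proof}

We say that $M$ has a \emph{connection} if $C^u$ is an admissible loop and $\pi(C^u)=C^s$. In that case $W^u=W^s$. Replacing $\lambda$ by $-\lambda$ reverses time and exchanges the letters $u$ and $s$. It preserves the hypothesis and the conclusions of Theorem \ref{main2}, as well as the existence of a connection.

\begin{prop}\label{step2}
If $M$ has no connection, then $\tau$ is bounded along every admissible path in $B^u$.
\end{prop}

We say that $M$ has a \emph{crossing} if there is a compact admissible arc $J\subsetneq C^u$, possibly a single point, with the following properties. First, $\pi(J)\subset C^s$. Second, let $g$ be the holonomy map to $\Sigma^s$ that extends $\pi|_J$ to a neighborhood of $J$ in $\Sigma^u$. Then there are points of $C^u$ arbitrarily close to $J$ on one side that $g$ maps into $\Int B^s$, and points arbitrarily close to $J$ on the other side that $g$ maps outside $B^s$.

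\begin{prop}\label{step3}
If $M$ has no connection then, possibly after reversing time, it has a crossing.
\end{prop}

\begin{prop}\label{step4}
If $M$ has a crossing or a connection, then $\Int M$ contains infinitely many homoclinics to $P$ and infinitely many periodic orbits. If $M$ has a crossing, it contains a compact invariant set with positive topological entropy.
\end{prop}

Propositions \ref{step3} and \ref{step4} prove Theorem \ref{main2}. Together with Proposition \ref{step1} they prove Theorem \ref{main1}, because (i)--(iii) are not affected by a time change.

\begin{proof}[Proof of Corollary \ref{rtbp}]
Albers, Frauenfelder, van Koert and Paternain \cite[Theorem A]{AFKP} proved that the regularized component is of contact type for $E$ slightly above $L_1(\mu)$. We use the following version, which is \cite[Theorem 1.6 (i), (iii)]{LS1} and holds for every $0<\mu<1$. The component carries a contact form $\lambda_E$, a primitive of the symplectic form, whose Reeb flow reparametrizes the regularized flow. As $E\to L_1(\mu)^+$, the forms $\lambda_E$ converge in $C^\infty_{\rm loc}$ to a contact form on the critical level minus $l_1$.

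Step 1 of Section \ref{s_contact} is local and shows that both regions are chambers. The Reeb period of the Lyapunov orbit is the symplectic area of a hemisphere, so it tends to $0$. By \eqref{straight}, every other periodic orbit leaves a fixed neighborhood of $l_1$. Outside a smaller neighborhood the Reeb fields converge to a nonvanishing field, so the period of such an orbit is bounded below independently of $E$. Now apply Theorem \ref{main2}.
\end{proof}

\section{Proof of Proposition \ref{step1}}\label{s_contact}

We check the behavior of the flow at $\partial S_E$, estimate actions, and then find the contact form by duality.

\emph{Step 1: the boundary.} The restriction of $H$ to $\{q_1+p_1=0\}$ has a nondegenerate minimum at $p_c$. Thus $\partial S_E$ is a sphere of diameter $O(\sqrt E)$. On it, the derivative of $q_1+p_1$ along the flow is $(a+b)p_1$. So the flow crosses the two hemispheres in opposite directions.

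The equator $P_E$ is an invariant circle. Along it the radial derivative of $H$ in the $(q_2,p_2)$-plane is nonzero, and the angle in that plane turns with speed $\nu+O(\sqrt E)$. This angle, suitably normalized, and the functions $q_1,p_1$ give the coordinates required in Definition \ref{def_chamber}. By \eqref{straight}, $P_E$ is hyperbolic.

\emph{Step 2: actions.} In the original Darboux coordinates put
$$\lambda'=\frac12\sum_{i=1}^2(p_i\,dq_i-q_i\,dp_i)+\frac12\,d(p_1^2-q_1^2).$$
By \eqref{quad},
$$\lambda'(X_H)=\alpha(q_1^2-q_1p_1+p_1^2)+\frac\nu2(q_2^2+p_2^2)+O(|z|^3),$$
which is positive on a punctured neighborhood of $p_c$. There $\lambda=\lambda'+dG$ with $G(p_c)=0$. In particular, the action $\int_{P_E}\lambda$ is positive and is $O(E)$.

Return to the coordinates of \eqref{straight}, and let $N_\rho$ be the part of $S_E$ near $p_c$ where $|q_1|,|p_1|\leq\rho$. If $E\leq\rho^2$, then $N_\rho$ lies within distance $O(\rho)$ of $p_c$. Hence any orbit segment in $N_\rho$ has action at least $-C\rho$, with $C$ independent of $\rho$ and $E$.

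Fix a small $\rho_0>0$ and take $\rho<\rho_0/2$. Consider a full orbit contained in $S_E$. By \eqref{straight} it has $q_1,p_1\geq0$ while in $N_{\rho_0}$. Each of its visits to $N_\rho$ that ends is followed by a run outside $N_\rho$, during which $p_1$ increases from $\rho$ to $\rho_0$. By Hypothesis 2, the part of the run with $p_1\geq\rho_0/2$ has action at least some $c_0>0$, independent of $\rho$ and of small $E$.

Fix $\rho$ with $C\rho\leq c_0/2$. By Hypothesis 2 again, $\lambda(X_H)\geq c_1>0$ on $S_E\setminus N_\rho$ for all small $E$. Each visit to $N_\rho$ costs at most half the action of the run that follows it. So every segment of our orbit satisfies
\begin{equation}\label{action}
\text{action}\ \geq\ \frac{c_1}{2}\cdot(\text{time spent outside }N_\rho)-C\rho.
\end{equation}
Averaging \eqref{action} over long segments gives
$$\int\lambda(X_H)\,d\mathfrak m\geq\frac{c_1}{2}\,\mathfrak m(S_E\setminus N_\rho)$$
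for every invariant probability measure $\mathfrak m$ supported in $S_E$. The right side vanishes only if $\mathfrak m$ is supported on $P_E$. Hence $\int\lambda(X_H)\,d\mathfrak m>0$ in all cases.

A periodic orbit other than $P_E$ spends, in each period, a definite time outside $N_\rho$. Indeed, it either contains a run or stays in a fixed compact set where $X_H\neq0$. So its action is bounded below independently of $E$.

\emph{Step 3: the contact form.} We use the duality argument of Sullivan \cite{Sul} and McDuff \cite{McD}. Suppose that no function $\lambda(X_H)+du(X_H)$, with $u$ smooth, is positive on $S_E$. The Hahn--Banach theorem then gives a probability measure $\mathfrak m$ on $S_E$ with $\int du(X_H)\,d\mathfrak m=0$ for all $u$ and $\int\lambda(X_H)\,d\mathfrak m\leq0$. The first condition says that $\mathfrak m$ is invariant, and this contradicts Step 2.

Thus some $\lambda+du$ is positive on $X_H$ along $S_E$. It restricts to a contact form near $S_E$ in $H^{-1}(E)$, whose Reeb periods are the actions estimated in Step 2. \qed

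\section{Proof of Proposition \ref{step2}}\label{s_key}

Throughout this section $M$ has no connection. We must exclude an admissible path along which $\tau\to\infty$.

The plan is as follows. Short admissible paths project injectively to $B^s$, which has finite area. This will allow us to replace a bad path by a much shorter one, without much change in the transit time of its starting point. The shorter path can be moved forward by the flow for a long time and still be short. Repeating the two operations makes the transit time of the starting point negative, which is absurd.

\subsection{Slices and constants}

There is $0<\kappa<T/2$ such that $P$ is the only periodic orbit in $M$ with period at most $T+\kappa$. Otherwise a sequence of other periodic orbits would converge to an orbit of period at most $T$, hence to $P$, and would eventually lie in $\N$.

Let $\Delta_0=\{\vartheta=0,\ 0\leq q,p\leq\delta_0\}$, and call its subset $\{q,p\leq\delta_0/2\}$ its \emph{core}. Choose $\delta_0\leq\delta/2$ so small that
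$$\Delta_0=K\cap\{\vartheta=0,\ |q|,|p|\leq\delta_0\},$$
and that an orbit starting in $\Delta_0$ stays in $\N$, and returns to $\{\vartheta=0\}$ at most once, during the time $(0,T+\kappa]$.

By the choice of $\kappa$, each point of $K\setminus P$ is the center of a small closed transverse disk in $\Int M$ with the following property:
\begin{equation}\label{noreturn}
\text{no orbit segment in $M$ of duration in $(0,T+\kappa]$ has both ends on the disk.}
\end{equation}
We regard it as a round Euclidean disk, and its core is the concentric disk of half the radius. By compactness there are finitely many such disks $\Delta_1,\dots,\Delta_m$, and a time $T_0$, such that every orbit segment in $K$ of duration $T_0$ meets the core of one of $\Delta_0,\dots,\Delta_m$.

We call $\Delta_0,\dots,\Delta_m$ \emph{slices}. They are convex in their coordinates, and lengths are measured in these coordinates. Since $\Delta_0\subset K$ and the other slices stay away from $P$, there is $T_1$ such that every point of a slice lying in $\Min$ reaches $B^u$ within time $T_1$. Put
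$$L=T_1+2T+2.$$
By compactness there are $r>0$ and $\Lambda\geq1$ with the following properties.
\begin{itemize}
\item[(R1)] $|\int_\gamma\lambda|\leq\kappa$ for every path $\gamma$ of length at most $r$ in a slice.
\item[(R2)] If an admissible path of length at most $r$ in a slice contains a point with $\tau\leq L+T_0+1$, then $\tau$ is bounded along it.
\item[(R3)] Suppose that an orbit segment in $M$ of duration $t\in[L,L+T_0]$ goes from $y\in\Delta_i$ to the core of $\Delta_j$. Then its holonomy is defined and $\Lambda$-Lipschitz on the closed $r$-ball about $y$ in $\Delta_i$, and its travel time differs from $t$ by less than $1$. It takes values in $\Delta_j$ if $j\geq1$, and in $\{\vartheta=0,\ |q|,|p|\leq\delta_0\}$ if $j=0$.
\end{itemize}
For (R2), choose $r$ so that $\tilde\tau$ is defined on the closed $r$-ball about each such point, and recall that $\tau=\tilde\tau$ along the path.

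A \emph{runaway} is an admissible path $\gamma:[0,1)\to\Delta_i$, for some $i$, with $\tau(\gamma(s))\to\infty$ as $s\to1$.

\begin{lem}\label{push}
If $\gamma$ is a runaway of length $\ell\leq r$, then there is a runaway $\hat\gamma$ of length at most $\Lambda\ell$ with $\pi\circ\hat\gamma=\pi\circ\gamma$ and $\tau\circ\hat\gamma\leq\tau\circ\gamma-(L-1)$.
\end{lem}

\begin{proof}
By (R2), $\tau>L+T_0+1$ along $\gamma$. The forward orbit of the limit point $y$ of $\gamma$ stays in the closed set $M\setminus\Mout$ forever, and therefore lies in $K$ after time $T_1$. So it meets the core of some $\Delta_j$ at a time in $[L,L+T_0]$. Let $\hat\gamma$ be the image of $\gamma$ under the holonomy in (R3). Its points are past $\Min$ and have not reached $B^s$, so they lie in $K$. Hence $\hat\gamma$ lies in $\Delta_j$, also when $j=0$.
\end{proof}

\subsection{Short paths project injectively}

The hypothesis on periods is used, through the choice of slices, in the next lemma.

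\begin{lem}\label{inj}
If two distinct points of a slice are joined in it by an admissible path of length at most $r$, then they have distinct images under $\pi$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{basic}(a) we may take the path $\gamma$ to be simple, so that $\pi\circ\gamma$ is locally injective. Restrict $\gamma$ to a shortest parameter interval whose ends have the same projection. Then $c=\pi\circ\gamma$ is a Jordan curve in $B^s$, so $|\int_c\lambda|\leq T$. The endpoints of $\gamma$ are distinct points of one orbit. By \eqref{lag} and (R1), they are joined by an orbit segment in $M$ of duration at most $T+\kappa$. For the slices $\Delta_1,\dots,\Delta_m$ this contradicts \eqref{noreturn}.

So $\gamma\subset\Delta_0$, and one endpoint is the first return of the other to $\{\vartheta=0\}$. We have $p>0$ along $\gamma$, since the points of $\Delta_0$ with $p=0$ never reach $B^s$. Let $\gamma$ flow forward to $\{p=\delta\}$. This takes place inside $\N\cap\{q\geq0,\ p>0\}$, and so before $B^s$ is reached. We obtain an admissible closed curve $c'$ in the annulus $\Sigma^u\setminus\Int B^u$, which winds once in the $\vartheta$-direction. It is simple, because it projects to $c$.

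Thus $c'$ encloses $\Int B^u$, and by \eqref{lag}
$$T\leq\Big|\int_{c'}\lambda\Big|=\Big|\int_c\lambda\Big|\leq T.$$
Equality forces $c'=C^u$ and $c=C^s$. Then $M$ has a connection, contrary to our assumption.
\end{proof}

\subsection{Walls}

A \emph{wall} is a compact set $\Gamma\subset B^s$, together with a bounded function $\psi:\Gamma\to\R$, such that any two distinct points $x,x'\in\Gamma$ are joined by a simple rectifiable arc $c\subset\Gamma$ with
$$\int_c\lambda=\psi(x')-\psi(x).$$
We do not ask that $\psi$ be continuous. We need the following examples.
\begin{itemize}
\item[(W1)] A point is a wall. So is $C^s$: cut it open at one point and take a primitive of $\lambda$.
\item[(W2)] Let $Y\subset\T$ be a compact convex subset of a slice, on which $\tau$ is continuous and $\pi$ is injective. Then $\pi(Y)$ is a wall. To see this, fix $z_0\in Y$ and let $\psi(\pi(z))$ be the integral of $\lambda$ over $\pi([z_0,z])$. Join two points of $Y$ directly if they lie on one ray from $z_0$, and through $z_0$ otherwise.
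\item[(W3)] Let $\Gamma,\Gamma'$ be disjoint walls. Let $c\subset B^s$ be a simple rectifiable arc that meets $\Gamma$ only at its first point and $\Gamma'$ only at its last point. Then $\Gamma\cup c\cup\Gamma'$ is a wall: extend $\psi$ along $c$ by integration, and add a constant to the function on $\Gamma'$.
\end{itemize}
The \emph{height} of a point $z\in\pi^{-1}(\Gamma)$ is
$$h(z)=\tau(z)-\psi(\pi(z)).$$
For a fixed wall, heights are bounded below.

\begin{lem}\label{height}
Let $\gamma$ be an admissible path of length at most $r$ in a slice, whose endpoints $z,z'$ project to a wall $\Gamma$. Assume that no other point of $\gamma$ projects to $\Gamma$, or that $\Gamma=C^s$. Then $|h(z')-h(z)|\leq T+\kappa$.
\end{lem}

\begin{proof}
We may assume that $z\neq z'$ and that $\gamma$ is simple. By Lemma \ref{inj}, $\pi\circ\gamma$ is a simple arc. Let $c\subset\Gamma$ be an arc from $\pi(z)$ to $\pi(z')$ as in the definition of a wall. By \eqref{lag},
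$$h(z')-h(z)=\Big(\int_{\pi\circ\gamma}\lambda-\int_c\lambda\Big)-\int_\gamma\lambda.$$
Under the first assumption, $\pi\circ\gamma$ and $c$ form a Jordan curve in $B^s$. So the bracket has absolute value at most $T$, and (R1) finishes the proof. If $\Gamma=C^s$, push the interior of $c$ slightly into $\Sigma^s\setminus B^s$, argue in the same way, and pass to the limit.
\end{proof}

We say that a runaway $\gamma$ \emph{issues from} $\Gamma$ if $\pi(\gamma(0))\in\Gamma$ and $\pi(\gamma(s))\in\Int B^s\setminus\Gamma$ for all $s>0$. Its height is $h(\gamma(0))$.

\subsection{An extremal runaway}

Suppose that Proposition \ref{step2} fails. By Lemma \ref{basic}(b) there is an admissible path in $B^u$ along which $\tau\to\infty$. The forward orbit of its limit point stays in $K$, so it meets a core. As in Lemma \ref{push}, the flow carries a final part of the path to a runaway.

By Lemma \ref{height}, $\tau$ is bounded on the set of points where a runaway of length at most $r$ projects to $C^s$. Passing to final parts, we therefore have arbitrarily short runaways that project into $\Int B^s$. Put
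$$\rho=\frac r4,\qquad \eta=\frac{\rho}{4\Lambda}.$$
We define a family $\G$ of walls in one of two ways.

\emph{Case 1: some runaway of length at most $2\rho$ issues from $C^s$.} Call a runaway \emph{short} if its length is at most $2\rho$. Let $\G$ consist of the walls that contain $C^s$ and from which a short runaway issues.

\emph{Case 2: no such runaway exists.} Call a runaway \emph{short} if its length is at most $\rho$. Let $\G$ consist of all walls from which a short runaway issues.

In both cases $\G$ is nonempty. In Case 2, take a short runaway $\gamma$ projecting into $\Int B^s$, and the one-point wall $\{\pi(\gamma(0))\}$. By Lemma \ref{inj}, $\gamma$ projects to this point only when it passes through $\gamma(0)$. There is a last such passage, because $\tau\to\infty$, and we discard what precedes it.

Let $A>0$ be a lower bound for the areas of the closed $\eta$-balls in the slices. Walls have area at most $T$, so we can make the following two choices.
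\begin{itemize}
\item Choose $\Gamma\in\G$ such that every wall in $\G$ has area less than $\operatorname{area}(\Gamma)+A$.
\item Choose a short runaway $\gamma$ issuing from $\Gamma$ such that every short runaway issuing from $\Gamma$ has height greater than $h(\gamma(0))-1$.
\end{itemize}
Let $\Delta$ be the slice of $\gamma$, and put
$$\OO=\{z\in\Delta\cap\T:\ \tau(z)>0,\ \pi(z)\in\Int B^s\setminus\Gamma\}.$$
This set is open in $\Delta$, and $\tau$ is continuous on it. By (R2) it contains $\gamma(s)$ for all $0<s<1$.

\begin{lem}\label{thin}
For each $0<s<1$, the ball $Y=\{z\in\Delta:|z-\gamma(s)|\leq\eta\}$ is not contained in $\OO$.
\end{lem}

\begin{proof}
Suppose that $Y\subset\OO$. Any two points of $Y\cup\gamma([0,1))$ are then joined by an admissible path of length at most $2\rho+2\eta\leq r$. By Lemma \ref{inj}, $\pi$ is injective on this set. By (W2), $\pi(Y)$ is a wall. It is disjoint from $\Gamma$ and has area at least $A$.

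Let $s_1>0$ be the first parameter with $\gamma(s_1)\in Y$. Choose a simple rectifiable arc $c\subset\pi(\gamma([0,s_1]))$ from $\pi(\gamma(0))$ to $\pi(\gamma(s_1))$. It meets $\Gamma$ only at its first point and, by injectivity, meets $\pi(Y)$ only at its last point. By (W3), $\Gamma'=\Gamma\cup c\cup\pi(Y)$ is a wall.

By injectivity again, a point of $\gamma$ that projects to $\Gamma'$ lies in $\gamma([0,s_1])\cup Y$, where $\tau$ is bounded. So there is a last parameter $s_2$ with $\pi(\gamma(s_2))\in\Gamma'$. The path $\gamma|_{[s_2,1)}$ is a short runaway issuing from $\Gamma'$. Thus $\Gamma'\in\G$ and $\operatorname{area}(\Gamma')\geq\operatorname{area}(\Gamma)+A$, contrary to the choice of $\Gamma$.
\end{proof}

Now define two subsets of $(0,1)$.
\begin{itemize}
\item $s\in Z_0$ if some admissible path in $\Delta$ of length less than $2\eta$ starts at a point over $\Gamma$, lies in $\OO$ afterwards, and ends at $\gamma(s)$.
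\item $s\in Z_\infty$ if some runaway in $\OO$ of length less than $2\eta$ starts at $\gamma(s)$.
\end{itemize}
Both sets are open, as one sees by adding small pieces of $\gamma$. The set $Z_0$ contains all $s$ near $0$, and $Z_\infty$ contains all $s$ near $1$.

We claim that they cover $(0,1)$. By Lemma \ref{thin} and convexity, there is a straight segment $[\gamma(s),y]\subset\Delta$ of length at most $\eta$ whose only point outside $\OO$ is $y$. If $\tau\to\infty$ along it, then $s\in Z_\infty$.

Otherwise the closed segment is admissible, by Lemma \ref{basic}(b). The reversed segment followed by $\gamma|_{[s,1)}$ is then a runaway of length at most $r$. So $\tau(y)>0$ by (R2), and hence $\pi(y)\in\Gamma\cup C^s$. In Case 1 we have $C^s\subset\Gamma$. In Case 2 this runaway has length at most $\rho+\eta\leq2\rho$, so it cannot issue from $C^s$, and $\pi(y)\notin C^s$. In both cases $\pi(y)\in\Gamma$, and $s\in Z_0$. This proves the claim.

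Since $(0,1)$ is connected, there is $s\in Z_0\cap Z_\infty$. Joining the two paths at $\gamma(s)$ gives a runaway $\gamma'$ that issues from $\Gamma$ and has length less than $4\eta$. The points $\gamma(0)$ and $\gamma'(0)$ are joined, through $\gamma(s)$, by an admissible path of length at most $2\rho+2\eta\leq r$ whose other points lie in $\OO$. By Lemma \ref{height},
$$h(\gamma'(0))\leq h(\gamma(0))+T+\kappa.$$
Finally apply Lemma \ref{push} to $\gamma'$. The resulting runaway issues from $\Gamma$ and has length at most $4\Lambda\eta=\rho$, so it is short. Its height is at most
$$h(\gamma(0))+T+\kappa-(L-1)\leq h(\gamma(0))-1.$$
This contradicts the choice of $\gamma$ and proves Proposition \ref{step2}. \qed

\section{Proof of Proposition \ref{step3}}\label{s_cross}

Assume that $M$ has no connection. We want to find a crossing.

First, some $z\in\Int B^u$ flows to $\Int B^s$. Indeed, let $Z\subset U_1$ be the set of points whose forward orbits stay in $M$. The flow maps $Z\times[0,\infty)$ injectively into $M$, which has finite volume. So $Z$ has zero area. Any other orbit entering through $U_1$ crosses $\Int B^u$ and then $\Int B^s$.

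Next we claim that a point of $C^u$ flows to $\Int B^s$, or a point of $\Int B^u$ flows to $C^s$. Suppose that neither happens. Identify $B^u$ with a round disk, and let $y\in C^u$. The segment $[z,y]$ has a first point $y'$ outside the open set $B^u\cap\pi^{-1}(\Int B^s)$. By Proposition \ref{step2} and Lemma \ref{basic}(b), the segment $[z,y']$ is admissible and $\pi(y')\in C^s$. Our supposition forces $y'=y$. As $y$ is arbitrary, $\pi$ maps $\Int B^u$ into $\Int B^s$ and $C^u$ into $C^s$.

The function $\tilde\tau$ defined near $y$ agrees with $\tau$ on a final part of $[z,y)$. By connectedness they agree at all points of $\Int B^u$ near $y$, and by passing to the limit they agree at the nearby points of $C^u$. So $\tau$ is continuous on $C^u$. Then $\pi:C^u\to C^s$ is a continuous injection between circles, and hence is onto. This is a connection, and the claim follows.

Reversing time if necessary, we may assume that a point of $C^u$ flows to $\Int B^s$. Parametrize $C^u$ by a loop $\gamma:[0,1]\to C^u$ starting at that point, and let
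$$s_1=\sup\{s:\gamma|_{[0,s]}\text{ is admissible}\}>0.$$
By Proposition \ref{step2} and Lemma \ref{basic}(b), $\gamma|_{[0,s_1]}$ is admissible. If $s_1=1$, then $\pi(C^u)$ is a Jordan curve in $B^s$ that encloses the area $T$, by \eqref{lag}. It must be $C^s$, which is impossible. So $s_1<1$.

By maximality, the holonomy at $\gamma(s_1)$ maps $\gamma(s)$ outside $B^s$ for values $s>s_1$ arbitrarily close to $s_1$. In particular $\pi(\gamma(s_1))\in C^s$. Put
$$s_0=\sup\{s<s_1:\pi(\gamma(s))\in\Int B^s\}.$$
Then $0<s_0\leq s_1<1$, and the arc $J=\gamma([s_0,s_1])$ is a crossing. \qed

\section{Proof of Proposition \ref{step4}}\label{s_dyn}

The mechanisms in this section are known. A topological crossing gives a horseshoe, as in Burns and Weiss \cite{BW}. A connection gives an infinite twist, as in \cite{dPS2}. We include proofs because no surface of section is available.

We use the smooth normal form of an area-preserving map at a hyperbolic fixed point with positive eigenvalues \cite{Ste,BLW}. It gives smooth coordinates $(x,y)$, $|x|,|y|\leq\delta_1$, on a small transversal to $P$ in which the return map is
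$$f(x,y)=\big(xe^{-\beta(xy)},\,ye^{\beta(xy)}\big),$$
with $\beta$ smooth and positive. We arrange that the positive $x$-axis lies in $W^s$ and the positive $y$-axis in $W^u$. The quadrant $x,y>0$ then corresponds to $q,p>0$.

\subsection{The case of a crossing}

Use the flow to move $J$ to the positive $y$-axis and $\pi(J)$ to the positive $x$-axis, and enlarge the arc slightly. We get an interval $\{0\}\times[y_1,y_2]$ with $1<y_2/y_1<e^{\beta(0)}$, and a holonomy map $G$ from a neighborhood of it to $(0,\delta_1)\times(-\delta_1,\delta_1)$. The map $G$ follows orbit segments in $\Int M$, and it sends the two endpoints to opposite sides of the $x$-axis.

For small $\epsilon>0$, the rectangle $Q=[-\epsilon,\epsilon]\times[y_1,y_2]$ is disjoint from its iterates under $f$, and $G$ sends its bottom and top sides to opposite sides of the $x$-axis. Extend $\beta$ to $\R$ with values between two positive constants, and put $F_n=f^n\circ G:Q\to\R^2$. For all $n$ beyond some $n_0$, the following hold:
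\begin{itemize}
\item $F_n(Q)\subset\{0<x<\epsilon\}$;
\item of the bottom and top sides of $Q$, one is mapped into $\{y>y_2\}$ and the other into $\{y<0\}$.
\end{itemize}
The compact sets $Q_n=Q\cap F_n^{-1}(Q)$ are pairwise disjoint. If $z\in Q_n$, the points $f^jG(z)$ with $0\leq j\leq n$ lie in $(0,\delta_1)\times(0,y_2]$. So $z$ is joined to $F_n(z)$ by a true orbit segment in $\Int M$.

Each component of $F_n(z)-z$ has opposite signs on the corresponding pair of sides of $Q$. By the Poincar\'e--Miranda theorem, $F_n$ has a fixed point. The resulting periodic orbits come arbitrarily close to $P$ as $n\to\infty$, so there are infinitely many.

Every path in $Q$ from the bottom to the top contains a subpath that $F_n$ maps to a path in $Q$ joining these two sides. Apply this to $\{0\}\times[y_1,y_2]$. The image of the new path under $G$ meets the $x$-axis. This gives a homoclinic that makes $n$ turns near $P$ between two excursions along $G$. Letting $n\to\infty$, we get infinitely many homoclinics.

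Finally, let $F=F_n$ on $Q_n$ for $n\in\{n_0,n_0+1\}$. By the same property of paths, every finite word in these two symbols is the itinerary of a point under $F$. By compactness, so is every bi-infinite sequence. The flow times of $F$ are bounded, and the two sets $Q_n$ are a positive distance apart. Hence the corresponding compact invariant set of the flow has positive topological entropy.

\subsection{The case of a connection}

Every point of $C^u$ lies on its own homoclinic, so it remains to find periodic orbits.

Put $I=xy$. For small $|I|$, the quotient of $\{y>0\}$ by $f$ is an annulus with coordinates $I$ and $\theta=\log y/\beta(I)\in\R/\Z$. The flow identifies it with a neighborhood of $C^u$ in $\Sigma^u$. In the same way, $I$ and $\theta'=-\log x/\beta(I)$ are coordinates near $C^s$ in $\Sigma^s$. In both annuli, $I>0$ is the side outside the disk. An orbit that passes near $P$ with $I>0$ goes from $(\theta',I)$ to $(\theta,I)$, where
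$$\theta=\theta'+\frac{\log I}{\beta(I)}.$$

The holonomy along the connection preserves $\int\lambda$ on loops. This integral equals $-T$ on both circles $\{I=0\}$, oriented by $\theta$ and $\theta'$. On a circle $\{I=\text{const}\}$ its absolute value exceeds $T$ exactly when $I>0$. So the holonomy has degree one and preserves the side $I>0$. It therefore has the form $(\theta,I)\mapsto(u(\theta,I),\,I\,v(\theta,I))$, with $u,v$ smooth, $v>0$ and $u(\theta+1,I)=u(\theta,I)+1$.

For small $I>0$ we obtain a return map $F(\theta,I)=(\Theta,I')$ to the first annulus, with
$$I'=Iv,\qquad \Theta=u+\frac{\log I'}{\beta(I')}.$$
As $I\to0^+$ we have, uniformly in $\theta$,
$$\Theta-\theta\to-\infty,\qquad \partial_I\Theta=\frac1{\beta(0)I}+O(|\log I|)>0.$$
Hence for each large integer $k$, the equation $\Theta=\theta-k$ defines a closed graph $c_k=\{I=I_k(\theta)\}$, and $I_k\to0$ as $k\to\infty$.

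On $c_k$ the map $F$ preserves $\theta$ modulo $1$, so $F(c_k)$ is also a graph over the circle. The two graphs have the same integral of $\lambda$. They must intersect, since otherwise they would bound an annulus of zero area. An intersection point is a fixed point of $F$. The corresponding periodic orbits lie in $\Int M$ and come arbitrarily close to $P$ as $k\to\infty$, so there are infinitely many. \qed

\end{document}
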